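\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\dbar}{\overline\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Pluriharmonic measure on $C^2$ pseudoconvex domains]
{Absolute continuity of pluriharmonic measure on bounded pseudoconvex domains with $C^2$ boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
On every bounded pseudoconvex domain $\Omega\Subset\C^n$ with $C^2$ boundary,
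we show that Demailly's pluriharmonic measure has the same null sets as the
Levi measure. In particular, it is carried by the strongly pseudoconvex points.
Demailly proved this in 1987 for domains with a $C^2$ plurisubharmonic
defining function. The density belongs to $L^p$ for some $p=p(\Omega)>1$.
Worm domains in $\C^2$ show that no single $p>1$ serves for all smooth domains.
\bigskip

\noindent{\textsc{Mathematics Subject Classification} (2020):
32U35, 32W20, 32T27.}

\smallskip

\noindent{\textsc{Keywords}: Pluriharmonic measure, pluricomplex Poisson kernel,
Monge--Amp\`ere operator.}
\end{abstract}
\maketitle

\section{Introduction}

In 1916, F. and M. Riesz \cite{Riesz} proved that harmonic measure and arc
length have the same null sets on a rectifiable Jordan curve.
In several variables, harmonic measure is not a biholomorphic invariant.
Demailly \cite{Demailly} constructed an invariant substitute, the
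pluriharmonic measure, from the pluricomplex Green function.
His construction also underlies the Hardy spaces of Poletsky--Stessin
\cite{PS}, and it was extended to Cegrell's classes in \cite{CK}.
The question that corresponds to the Riesz theorem is to determine the null
sets of this measure.

Let $\Omega\Subset\C^n$, $n\ge2$, be a pseudoconvex domain with $C^2$ boundary,
let $\delta$ be the distance to $\partial\Omega$, and normalize $d^c$ by
$dd^c=i\partial\dbar$. By an \emph{exhaustion of finite mass} we mean a
continuous plurisubharmonic function $u:\Omega\to[-\infty,0)$ that tends to
$0$ at $\partial\Omega$ and satisfies $\int_\Omega(dd^cu)^n<\infty$.
Such a function has a boundary measure $\mu_u$ on $\partial\Omega$, which
equals $d^cu\wedge(dd^cu)^{n-1}$ when $u$ is smooth up to the boundary.
The pluricomplex Green function $g_a$ with pole $a\in\Omega$ is an exhaustion
of finite mass. The \emph{pluriharmonic measure} at $a$ is the probability
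measure $\omega_a=\pi^{-n}\mu_{g_a}$. It satisfies
\begin{equation}\label{eq:Jensen}
 V(a)\le\int_{\partial\Omega}V\,d\omega_a
\end{equation}
for every plurisubharmonic $V\in C(\overline\Omega)$.
The natural measure to compare it with is the \emph{Levi measure}
\[
 \lambda=d^c\rho\wedge(dd^c\rho)^{n-1}\big|_{\partial\Omega}
 =c_n\,\mathcal L\,\sigma.
\]
Here $\rho$ is a $C^2$ defining function with $|\nabla\rho|=1$ on
$\partial\Omega$, $\mathcal L$ is the determinant of its Levi form, and
$\sigma$ is surface measure.

If $\Omega$ has a $C^2$ plurisubharmonic defining function, then $-g_a$ is
comparable to $\delta$ near the boundary. Demailly's comparison theorem then
makes $\omega_a$ comparable to $\lambda$, and so $\omega_a$ is carried by
the strongly pseudoconvex points \cite{Demailly}.
The density, called the pluricomplex Poisson kernel, has been studied in
detail on strongly convex domains \cite{BPT}, by means of Lempert's theory
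\cite{Lempert}, and on strongly pseudoconvex domains \cite{BST}.
However, a smooth pseudoconvex domain need not have a plurisubharmonic
defining function, even locally \cite{DFworm,Fornaess,Behrens}.
In general one knows only that $-g_a=O(\delta^\eta)$ for some $\eta>0$,
by Diederich--Forn{\ae}ss \cite{DF}, and the exhaustions that give this bound
have infinite mass. This leaves open whether $\omega_a$ can have a singular
part, or can charge the weakly pseudoconvex points. To our knowledge neither
possibility has been excluded, even for smooth domains in $\C^2$.

Our main result excludes both. Put
\[
 \Lambda(a)=\frac1{\delta(a)}\log\frac{2\diam\Omega}{\delta(a)}.
\]
\begin{theorem}\label{th:main}
Let $\Omega\Subset\C^n$ be a pseudoconvex domain with $C^2$ boundary.
\begin{enumerate}
\item For every exhaustion $u$ of finite mass, $\mu_u$ is absolutely continuous
with respect to $\lambda$, and $\mu_u\ge c_u\lambda$ for some $c_u>0$.
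In particular, the weakly pseudoconvex points form a $\mu_u$-null set.
\item There are $p=p(\Omega)>1$ and $C_\Omega>0$ such that the density
$P_a=d\omega_a/d\lambda$ satisfies
\begin{equation}\label{eq:main-Lp}
 \int_{\partial\Omega}P_a^{\,p}\,d\lambda\le C_\Omega\,\Lambda(a)^{n(p-1)},
 \ \ \ a\in\Omega.
\end{equation}
\end{enumerate}
\end{theorem}

The exponent must depend on the domain. For each $p>1$,
Proposition~\ref{ex:worm} gives a smooth worm domain in $\C^2$ on which
$P_a\notin L^p(\lambda)$. Thus the bounded density obtained by Demailly does
not persist in general. The power of $\delta(a)$ in \eqref{eq:main-Lp} is
attained on the ball; we do not know whether the logarithm is needed.

We record two consequences. The first is a quantitative form of the theorem
that the Shilov boundary lies in the closure of the strongly pseudoconvex
points \cite{HS,Basener}.
\begin{corollary}\label{cor:evaluation}
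For every $q>0$ and every $f\in\mathcal O(\Omega)\cap C(\overline\Omega)$,
\[
 |f(a)|^q\le C_\Omega\,\Lambda(a)^n\int_{\partial\Omega}|f|^q\,d\lambda,
 \ \ \ a\in\Omega.
\]
\end{corollary}
Fefferman's invariant measure $\mathcal L^{1/(n+1)}\sigma$
\cite{Fefferman} dominates a positive multiple of $\lambda$.
Hence point evaluations are bounded for its $L^2$ norm, and the associated
Szeg\H o kernel, studied in \cite{BL} in the strongly pseudoconvex case,
exists on every bounded pseudoconvex domain with $C^2$ boundary.

\begin{corollary}\label{cor:maps}
Let $F:\Omega\to\Omega'$ be a proper holomorphic map between bounded
pseudoconvex domains in $\C^n$ with $C^2$ boundaries. For $\sigma$-almost
every strongly pseudoconvex point $\xi\in\partial\Omega$, the cluster set of
$F$ at $\xi$ contains a strongly pseudoconvex point of $\partial\Omega'$.
\end{corollary}
By a theorem of Forstneri\v c--Rosay \cite{FR}, $F$ is H\"older continuous up
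to the boundary near each such $\xi$. See \cite{FL} for earlier work on
extension near strongly pseudoconvex points.

The proof rests on an idea of Xing \cite[Lemma~3.1]{Xing}, who used it to
solve the $H^p$-Corona problem without a plurisubharmonic defining function.
He isolates the indefinite part of the complex Hessian of $-\delta$ and
integrates it by parts in the normal direction. What remains has order zero
and is absorbed by the Hessian of $|z|^2$.
In \cite{Xing} this is done inside the Morrey--Kohn--H\"ormander inequality.
We do it against the closed positive current $(dd^cu)^{n-1}$.
The result is Proposition~\ref{prop:Hopf}: although $-u/\delta$ may be
unbounded, it is large only on a set of small Monge--Amp\`ere boundary mass.
On the complementary set we adapt Demailly's comparison argument, one scale
at a time.

\section{Preliminaries}\label{sec:prelim}
We write $\beta=dd^c|z|^2$ and $R=\sup_\Omega|z|$, and we use subscripts
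$j,\bar j$ for the derivatives $\partial/\partial z_j$,
$\partial/\partial\bar z_j$. The symbol $C_\Omega$ stands for a positive
constant that depends on $\Omega$ alone, not necessarily the same at each
occurrence. We use the Bedford--Taylor theory \cite{BT} for continuous
plurisubharmonic functions. In particular, $(dd^cu)^n$ and
$du\wedge d^cu\wedge(dd^cu)^{n-1}$ depend weakly continuously on $u$ under
locally uniform convergence.

\subsection{Boundary measures}
The following facts are proved in \cite{Demailly}.
Let $u$ be an exhaustion of finite mass. For $s>0$ put $u_s=\max\{u,-s\}$ and
\begin{equation}\label{eq:level-measure}
 \mu_{u,s}=(dd^cu_s)^n-\mathbf 1_{\{u\ge-s\}}(dd^cu)^n.
\end{equation}
This is a positive measure carried by $\{u=-s\}$.
For $\chi\in C^2(\overline\Omega)$, the Lelong--Jensen formula reads
\begin{equation}\label{eq:LJ}
 \int\chi\,d\mu_{u,s}
 =\int_{\{u<-s\}}\chi\,(dd^cu)^n
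 +\int_{\{u<-s\}}(-u-s)\,dd^c\chi\wedge(dd^cu)^{n-1}.
\end{equation}
As $s\downarrow0$, the measures $\mu_{u,s}$ converge weakly on
$\overline\Omega$, and $\mu_u$ is their limit. Replacing $u$ by some $u_s$
changes neither $\mu_u$ nor the total mass, so we may always take $u$ bounded.
Applying \eqref{eq:LJ} to $1$ and to $|z|^2$ gives
\begin{equation}\label{eq:energy}
 \int_\Omega(-u)\,\beta\wedge(dd^cu)^{n-1}\le R^2\int_\Omega(dd^cu)^n<\infty.
\end{equation}
The measure $(dd^cg_a)^n$ is $\pi^n$ times the unit mass at $a$, and
\begin{equation}\label{eq:Green-lower}
 g_a(z)\ge\log\frac{|z-a|}{\diam\Omega}.
\end{equation}

\subsection{Comparison with the Levi measure}
The two lemmas below are variants of the comparison theorems in
\cite[\S3]{Demailly}.

\begin{lemma}\label{lem:mass}
Let $D\Subset\Omega$ be open, and let $v_1,v_2$ be continuous plurisubharmonic
functions on $\Omega$ that agree outside a compact subset of $D$.
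Then the integral $\int_D\beta\wedge(dd^cv_1)^j\wedge(dd^cv_2)^{n-1-j}$
does not depend on $j$, and for $\chi\in C^2(\overline\Omega)$,
\[
 \left|\int_D\chi\,(dd^cv_1)^n-\int_D\chi\,(dd^cv_2)^n\right|
 \le C_\Omega\|\chi\|_{C^2}\sup_D|v_1-v_2|\int_D\beta\wedge(dd^cv_2)^{n-1}.
\]
\end{lemma}
\begin{proof}
The first assertion is Stokes' theorem. The difference in the second equals
\[
 \sum_{j=0}^{n-1}\int_D(v_1-v_2)\,dd^c\chi\wedge(dd^cv_1)^j\wedge(dd^cv_2)^{n-1-j},
\]
and $\pm dd^c\chi\le C_\Omega\|\chi\|_{C^2}\beta$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $u$ be a bounded exhaustion of finite mass and let $M>0$.
\begin{enumerate}
\item For every nonnegative $\chi\in C^2(\overline\Omega)$,
\[
 \limsup_{s\downarrow0}\int_{\{-u\le M\delta\}}\chi\,d\mu_{u,s}
 \le C_\Omega M^n\int_{\partial\Omega}\chi\,d\lambda.
\]
\item If $U\subset\C^n$ is open and $-u\ge M\delta$ on $U\cap\Omega$, then
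$\mu_u\ge C_\Omega^{-1}M^n\lambda$ on $U\cap\partial\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{DF}, there are a $C^2$ defining function $r$ and $0<\eta<1$ such that
$-(-r)^\eta$ is plurisubharmonic on $\Omega$. Put $\tau=-r$.
The function $\tau$ is comparable to $\delta$, and the boundary measure
$\lambda_r=d^cr\wedge(dd^cr)^{n-1}=|\nabla r|^n\lambda$ is comparable to
$\lambda$. It therefore suffices to prove the lemma with $\tau,\lambda_r$
in place of $\delta,\lambda$.

Let $f(t)=(1-t^\eta)_+^3$ and $w_\varepsilon=f(\tau/\varepsilon)$.
Then $w_\varepsilon$ is $C^2$ and plurisubharmonic on $\Omega$,
$0\le w_\varepsilon<1$, and $w_\varepsilon=0$ where $\tau\ge\varepsilon$.
With the derivatives of $f$ evaluated at $\tau/\varepsilon$, we have
\[
\begin{aligned}
 dd^cw_\varepsilon&=\varepsilon^{-1}|f'|\,dd^cr+\varepsilon^{-2}f''\,dr\wedge d^cr,\\
 \varepsilon^n(dd^cw_\varepsilon)^n&=|f'|^n(dd^cr)^n
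 +n\varepsilon^{-1}|f'|^{n-1}f''\,dr\wedge d^cr\wedge(dd^cr)^{n-1}.
\end{aligned}
\]
Fix $0<t<1$. The shell $\{t\varepsilon<\tau<\varepsilon\}$ has volume
$O(\varepsilon)$, and $\int_t^1n|f'|^{n-1}f''\,dx=|f'(t)|^n$.
Integration over the level sets of $\tau$ gives, as $\varepsilon\downarrow0$,
\begin{equation}\label{eq:layer}
\begin{gathered}
 \varepsilon^n\int_{\{\tau>t\varepsilon\}}\chi\,(dd^cw_\varepsilon)^n
 \longrightarrow|f'(t)|^n\int_{\partial\Omega}\chi\,d\lambda_r,\\
 \varepsilon^{n-1}\int_{\{\tau>t\varepsilon\}}
 \beta\wedge(dd^cw_\varepsilon)^{n-1}=O(1).
\end{gathered}
\end{equation}

(1) Define $t_0$ by $f(2t_0)=1/2$, and put
\[
 \varepsilon=s/M,\ \ \ W=s(4w_\varepsilon-2),\ \ \
 v=\max\{W,u_s\},\ \ \ D=\{\tau>t_0\varepsilon\}.
\]
Where $\tau\le2t_0\varepsilon$ we have $W\ge0$, so $v=W$.
Where $\tau\ge\varepsilon$ we have $W=-2s<u_s$, so $v=u_s$ near that set.
Also $0\le v-W\le2s$. On $\{u=-s\}$, the condition $-u\le M\tau$ means
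$\tau\ge\varepsilon$. Thus \eqref{eq:level-measure}, Lemma~\ref{lem:mass}
and \eqref{eq:layer} yield
\[
\begin{aligned}
 \int_{\{-u\le M\tau\}}\chi\,d\mu_{u,s}
 &\le\int_D\chi\,(dd^cv)^n
 =\int_D\chi\,(dd^cW)^n+O(s)\\
 &\longrightarrow(4M)^n|f'(t_0)|^n\int_{\partial\Omega}\chi\,d\lambda_r.
\end{aligned}
\]

(2) Let $\chi\in C_c^2(U)$ be nonnegative, and put
\[
 \varepsilon=2s/M,\ \ \ W=\tfrac s2w_\varepsilon-\tfrac{3s}4,\ \ \
 v=\max\{W,u_s\},\ \ \ D=\{u<-s/8\}.
\]
Since $W<-s/4$, we have $v=u_s$ where $u\ge-s/4$, and $0\le v-u_s\le s$.
On $U\cap\{\tau>\varepsilon/2\}$ we have $u<-s$, so this set lies in $D$ and
$v=W$ on it. By Lemma~\ref{lem:mass},
\[
 \int_{\{\tau>\varepsilon/2\}}\chi\,(dd^cW)^n
 \le\int_D\chi\,(dd^cu_s)^n
 +C_\Omega\|\chi\|_{C^2}\,s\int_D\beta\wedge(dd^cu)^{n-1}.
\]
Let $s\downarrow0$. The left side tends to
$(M/4)^n|f'(1/2)|^n\i\chi\,d\lambda_r$ by \eqref{eq:layer}.
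The first term on the right has upper limit at most $\int\chi\,d\mu_u$,
by \eqref{eq:level-measure} and the finiteness of the mass.
The last term tends to $0$ by \eqref{eq:energy} and dominated convergence,
because $s\mathbf 1_D\le-8u$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

The signed distance to $\partial\Omega$ is $C^2$ near $\partial\Omega$
\cite{KP}. Fix a defining function $\rho\in C^2(\overline\Omega)$ that equals
$-\delta$ on a collar $U=\{0<\delta<\varepsilon_0\}$.
The next lemma is the form of \cite[Lemma~3.1]{Xing} that we need.
A related cancellation of third derivatives of the distance function was
used by Chakrabarti--Harrington \cite{CH}.

\begin{lemma}\label{lem:normal}
There is a bounded continuous $(1,0)$-form $b$ on $\Omega$ such that
\begin{equation}\label{eq:normal-lower}
 dd^c\rho\ge2\re(i\partial\rho\wedge\bar b)-C_\Omega(-\rho)\beta,
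\end{equation}
and such that, for every smooth closed positive $(n-1,n-1)$-form $T$ on an open
set $D\subset\Omega$ and every real $f\in C_c^1(D)$,
\begin{equation}\label{eq:normal-parts}
 \left|\re\int_Di\partial f\wedge\bar b\wedge T\right|
 \le C_\Omega\int_D|f|\,\beta\wedge T.
\end{equation}
\end{lemma}

\begin{proof}
On $U$ we have $\sum_k\rho_k\rho_{\bar k}=1/4$. Thus the complex normal field
$L=4\sum_k\rho_{\bar k}\,\partial/\partial z_k$ satisfies $L\rho=1$.
Write $H(\xi,\zeta)=\sum\rho_{j\bar k}\xi_j\bar\zeta_k$, and choose a constant
$A$ with $H(L,L)\le2A$ on $U$. Define a $(1,0)$-form on $U$ by
\[
 b^0(\xi)=H(\xi,L)-A\,\partial\rho(\xi).
\]
Given $\xi\in\C^n$, put $c=\partial\rho(\xi)$. Then $\xi-cL\in\ker\partial\rho$.
Since $-\log\delta$ is plurisubharmonic by Oka's lemma, $H\ge0$ on
$\ker\partial\rho$. Hence
\[
\begin{aligned}
 H(\xi,\xi)&=H(\xi-cL,\xi-cL)+2\re\bigl(cH(L,\xi)\bigr)-|c|^2H(L,L)\\
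 &\ge2\re\bigl(c\,\overline{b^0(\xi)}\bigr).
\end{aligned}
\]
Let $b=\vartheta b^0$, where $\vartheta$ is a smooth cutoff that equals $1$
near $\partial\Omega$ and vanishes on $\{\delta\ge\varepsilon_0/2\}$.
Then \eqref{eq:normal-lower} holds where $\vartheta=1$. It holds elsewhere
because $-\rho$ is bounded below there.

Differentiating $\sum_k\rho_k\rho_{\bar k}=1/4$ gives two expressions for the
coefficients of $b^0$, namely
\[
 b^0_j=-4\sum_k\rho_{jk}\rho_{\bar k}-A\rho_j,\ \ \
 \overline{b^0_l}=4\sum_k\rho_{k\bar l}\rho_{\bar k}-A\rho_{\bar l}.
\]
We differentiate these in the sense of distributions. The Leibniz rule applies,
since the second derivatives of $\rho$ are continuous and $\rho_{\bar k}\in C^1$.
The terms $\rho_{jk\bar l}\rho_{\bar k}$ cancel, leaving
\[
 \frac{\partial b^0_j}{\partial\bar z_l}
 +\frac{\partial\overline{b^0_l}}{\partial z_j}
 =4\sum_k\bigl(\rho_{j\bar k}\rho_{k\bar l}-\rho_{jk}\rho_{\bar k\bar l}\bigr)
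 -2A\rho_{j\bar l}.
\]
It follows that the real $(1,1)$-current $\Xi=i\partial\bar b-i\dbar b$ has
bounded continuous coefficients, so that $\pm\Xi\le C_\Omega\beta$.
As $T$ is closed,
\[
 2\re\int_Di\partial f\wedge\bar b\wedge T=-\int_Df\,\Xi\wedge T
\]
for $f\in C_c^\infty(D)$, and by approximation for $f\in C_c^1(D)$.
This proves \eqref{eq:normal-parts}.
\end{proof}

\begin{proposition}\label{prop:Hopf}
There is $\gamma=\gamma(\Omega)>0$ such that, for every bounded exhaustion $u$
of finite mass and every $M>0$,
\begin{equation}\label{eq:Hopf}
 \liminf_{s\downarrow0}\mu_{u,s}\bigl(\{-u>M\delta\}\bigr)
 \le C_\Omega\int_\Omega\min\left\{1,\Bigl(\frac{-u}{M\delta}\Bigr)^\gamma\right\}(dd^cu)^n.
\end{equation}
\end{proposition}

\begin{proof}
Since $-\rho$ is comparable to $\delta$, we may replace $\delta$ by $-\rho$.
Let $0<\gamma\le1/12$, to be fixed below, and put
$\Theta(x)=e^{\gamma x}/(1+e^{\gamma x})$. Then
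\begin{equation}\label{eq:Theta}
 0<\Theta'\le\gamma\Theta,\ \ \ |\Theta''|\le\gamma\Theta'.
\end{equation}
For $\varepsilon>0$ and $x>0$, put
\[
 h(x)=x\,(1-\varepsilon/x)_+^3,\ \ \ k(x)=\int_0^x h(y)\,\frac{dy}y.
\]
The function $h$ is $C^2$. For $t=\varepsilon/x\le1$ we have
$h'=(1-t)^2(1+2t)$ and $h''=6t^2(1-t)/x$. Consequently,
\begin{equation}\label{eq:h}
 0\le\frac kx\le\frac hx\le h'\le1,\ \ \
 (xh'-h)^2=\tfrac32x^2hh'',\ \ \
 \int_\varepsilon^{2\varepsilon}h''\,dx=\tfrac12.
\end{equation}
Write $v=-u$, $\psi=\log\bigl(u/(M\rho)\bigr)$ and $T=(dd^cu)^{n-1}$.
We claim that
\begin{equation}\label{eq:basic}
 \int\Theta(\psi)\,h''(v)\,du\wedge d^cu\wedge T
 \le4(1+R^2)\int\Theta(\psi)\,h'(v)\,(dd^cu)^n.
\end{equation}

Both integrands vanish outside the compact set $K=\{u\le-\varepsilon\}$.
Choose an open set $D$ with $K\subset D\Subset\Omega$.
The standard regularizations of $u$ decrease uniformly to $u$ on $\overline D$.
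They are eventually negative there, and their sublevel sets at height
$-\varepsilon$ lie in $K$. Both sides of \eqref{eq:basic} pass to the limit.
So, in proving \eqref{eq:basic}, we may work on $D$ and assume that $u$ is smooth.

With $dV$ the Euclidean volume form, define functions $B,m\ge0$, and a positive
semidefinite real bilinear pairing of $(1,0)$-forms, by
\[
 \beta\wedge T=B\,dV,\ \ \ (dd^cu)^n=m\,dV,\ \ \
 \re(i\alpha\wedge\overline{\alpha'})\wedge T=\langle\alpha,\alpha'\rangle\,dV.
\]
We write $|\alpha|^2=\langle\alpha,\alpha\rangle$, so that $|b|^2\le C_\Omega B$.
Let
\[
 X=\partial\log v,\ \ \ Y=\partial\log(-\rho),\ \ \ Z=\partial\psi=X-Y.
\]
We have $dd^c\log v\wedge T=-(m/v+|X|^2)\,dV$. By \eqref{eq:normal-lower},
\[
 -dd^c\log(-\rho)\wedge T\ge\bigl(|Y|^2-2\langle Y,b\rangle-C_\Omega B\bigr)\,dV.
\]
Adding these and using $|Y|^2-|X|^2=|Z|^2-2\langle X,Z\rangle$, we obtain
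\begin{equation}\label{eq:psi}
 dd^c\psi\wedge T\ge\Bigl(|Z|^2-2\langle X,Z\rangle-2\langle Y,b\rangle
 -C_\Omega B-\frac mv\Bigr)\,dV.
\end{equation}

Consider $\Phi=h(v)\Theta(\psi)\in C_c^2(D)$. From now on $h,k$ and their
derivatives are evaluated at $v$, and $\Theta$ and its derivatives at $\psi$.
The chain rule and \eqref{eq:psi} give
\[
\begin{aligned}
 \frac{dd^c\Phi\wedge T}{dV}
 &\ge v^2h''\Theta|X|^2+2(vh'-h)\Theta'\langle X,Z\rangle
 +h(\Theta'+\Theta'')|Z|^2\\
 &\quad-2h\Theta'\langle Y,b\rangle-C_\Omega h\Theta'B
 -\Bigl(h'\Theta+\frac hv\Theta'\Bigr)m.
\end{aligned}
\]
By \eqref{eq:Theta} and \eqref{eq:h}, we have
$\Theta'+\Theta''\ge\frac34\Theta'$ and
\[
 2|vh'-h|\,\Theta'|X||Z|
 \le6v^2h''\Theta'|X|^2+\tfrac14h\Theta'|Z|^2
 \le\tfrac12v^2h''\Theta|X|^2+\tfrac14h\Theta'|Z|^2.
\]
Therefore
\begin{equation}\label{eq:Phi}
 \frac{dd^c\Phi\wedge T}{dV}
 \ge\tfrac12v^2h''\Theta|X|^2+\tfrac12h\Theta'|Z|^2
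 -2h\Theta'\langle Y,b\rangle-C_\Omega h\Theta'B-2h'\Theta m.
\end{equation}
We integrate this against $\varphi=1+R^2-|z|^2$, which satisfies
$1\le\varphi\le1+R^2$. Since $T$ is closed,
\begin{equation}\label{eq:Stokes}
 \int\varphi\,dd^c\Phi\wedge T=\int\Phi\,dd^c\varphi\wedge T=-\int h\Theta B\,dV.
\end{equation}

The term $\langle Y,b\rangle$ has no sign and is of size $B/\delta$, so it
must be integrated by parts. Since $Y=X-Z$ and $hX=\partial(k(v))$,
\[
 \varphi h\Theta'Y
 =\partial(\varphi k\Theta')-k\Theta'\partial\varphi
 -\varphi(k\Theta''+h\Theta')Z.
\]
Apply \eqref{eq:normal-parts} with $f=\varphi k\Theta'$. As $0\le k\le h$ and
$|\Theta''|\le\Theta'$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:mixed}
 2\left|\int\varphi h\Theta'\langle Y,b\rangle\,dV\right|
 \le\frac12\int h\Theta'|Z|^2\,dV+C_\Omega\int h\Theta'B\,dV.
\end{equation}
Combining \eqref{eq:Phi}, \eqref{eq:Stokes} and \eqref{eq:mixed}, we find
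\[
 \frac12\int v^2h''\Theta|X|^2\,dV+\int h\,(\Theta-C_1\Theta')B\,dV
 \le2(1+R^2)\int h'\Theta m\,dV.
\]
Here $C_1$ depends only on $\Omega$, and not on $\gamma,\varepsilon,M$ or $u$.
Fix $\gamma=\min\{1/12,1/C_1\}$. The second integral is then nonnegative
by \eqref{eq:Theta}. Since $v^2|X|^2\,dV=du\wedge d^cu\wedge T$, this proves
\eqref{eq:basic}.

We return to the original $u$. Multiply \eqref{eq:LJ} by $h''(s)$ and integrate
over $s>0$. For $\chi\in C_c^\infty(\Omega)$ the result is
\[
\begin{aligned}
 \int_0^\infty h''(s)\int\chi\,d\mu_{u,s}\,ds
 &=\int\chi h'(v)\,(dd^cu)^n+\int h(v)\,dd^c\chi\wedge T\\
 &=\int\chi h''(v)\,du\wedge d^cu\wedge T,
\end{aligned}
\]
where the second equality is Stokes' theorem. Thus the left side of
\eqref{eq:basic} equals $\int_0^\infty h''(s)\int\Theta(\psi)\,d\mu_{u,s}\,ds$.
By \eqref{eq:h}, there is $s\in[\varepsilon,2\varepsilon]$ with
\[
 \int\Theta(\psi)\,d\mu_{u,s}\le8(1+R^2)\int_\Omega\Theta(\psi)\,(dd^cu)^n.
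\]
Now $\Theta(\psi)\ge1/2$ where $-u>-M\rho$, while
$\Theta(\psi)\le\min\{1,e^{\gamma\psi}\}$ everywhere.
As $\varepsilon$ is arbitrary, \eqref{eq:Hopf} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that $u$ is bounded. Let $M>0$, and let
$\chi\in C^2(\overline\Omega)$ satisfy $0\le\chi\le1$.
Split $\int\chi\,d\mu_{u,s}$ over $\{-u\le M\delta\}$ and its complement.
Apply Lemma~\ref{lem:compare}(1) to the first part and
Proposition~\ref{prop:Hopf} to the second, and let $s\downarrow0$.
Letting $\chi$ decrease to the indicator function of a compact set, and then
using inner regularity, we obtain
\begin{equation}\label{eq:master}
 \mu_u(E)\le C_\Omega M^n\lambda(E)
 +C_\Omega\int_\Omega\min\left\{1,\Bigl(\frac{-u}{M\delta}\Bigr)^\gamma\right\}(dd^cu)^n
\end{equation}
for every Borel set $E\subset\partial\Omega$ and every $M>0$.

The last integral tends to $0$ as $M\to\infty$, by dominated convergence.
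Hence $\lambda(E)=0$ implies $\mu_u(E)=0$.
The classical Hopf lemma for subharmonic functions gives $-u\ge c\delta$ on
$\Omega$ for some $c>0$. So $\mu_u\ge c_u\lambda$ by
Lemma~\ref{lem:compare}(2). This proves (1).

For (2), take
\[
 u=\max\{g_a,-s_0\},\ \ \ s_0=\log\frac{2\diam\Omega}{\delta(a)}.
\]
Then $\mu_u=\pi^n\omega_a$, and $(dd^cu)^n$ has mass $\pi^n$ and is carried by
$\{g_a=-s_0\}$. By \eqref{eq:Green-lower}, this set lies in
$\{|z-a|\le\delta(a)/2\}$. Thus $-u/\delta\le2\Lambda(a)$ on it, and
\eqref{eq:master} becomes
\[
 \omega_a(E)\le C_2M^n\lambda(E)+C_2\bigl(\Lambda(a)/M\bigr)^\gamma,
 \ \ \ C_2=C_2(\Omega).
\]
For $E=\{P_a>2C_2M^n\}$, the first term on the right is at most
$\omega_a(E)/2$. Taking $M=\Lambda(a)x^{1/n}$, we get
\[
 \omega_a\bigl(\{P_a>2C_2\Lambda(a)^nx\}\bigr)\le2C_2\,x^{-\gamma/n},
 \ \ \ x>0.
\]
Let $p=1+\gamma/(2n)$. Since $\omega_a$ is a probability measure, it follows that
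\[
 \int P_a^{\,p}\,d\lambda=\int P_a^{\,p-1}\,d\omega_a
 \le C_\Omega\Lambda(a)^{n(p-1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:evaluation}]
Let $p'=p/(p-1)$. Apply \eqref{eq:Jensen} to $|f|^{q/p'}$ and use H\"older's
inequality:
\[
 |f(a)|^q\le\left(\int|f|^{q/p'}P_a\,d\lambda\right)^{p'}
 \le\left(\int P_a^{\,p}\,d\lambda\right)^{1/(p-1)}\int|f|^q\,d\lambda.
\]
The claim now follows from \eqref{eq:main-Lp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
Let $g'$ be a pluricomplex Green function of $\Omega'$, and put
$u'=\max\{g',-1\}$ and $u=u'\circ F$.
Outside a proper analytic set, $F$ is a covering with finitely many sheets,
say $N$. Monge--Amp\`ere measures of bounded plurisubharmonic functions do not
charge such sets. Hence $u$ is an exhaustion of finite mass, and
$F_*\mu_{u,s}=N\mu_{u',s}$ for $0<s<1$.

Push $\mu_{u,s}$ forward by $z\mapsto(z,F(z))$, and let $\nu$ be a weak limit
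point of these measures as $s\downarrow0$. Then $\nu$ has marginals $\mu_u$ and
$N\mu_{u'}$. It is carried by the pairs
$(\xi,\xi')\in\partial\Omega\times\partial\Omega'$ for which $\xi'$ lies in the
cluster set of $F$ at $\xi$. By Theorem~\ref{th:main} for $\Omega'$, the point
$\xi'$ is strongly pseudoconvex for $\nu$-almost every pair.
So the conclusion holds for $\mu_u$-almost every $\xi$.
By Theorem~\ref{th:main} for $\Omega$, it holds for $\lambda$-almost every $\xi$.
\end{proof}

\section{An example where the Poisson kernel is not in $L^p$}\label{sec:example}

Fix $\ell\ge2$. Let $\phi$ be a smooth even convex function on $\mathbb R$ that
vanishes on $[-\ell,\ell]$ and equals $e^{-1/(x-\ell)}$ for small $x-\ell>0$.
For $(z,w)\in(\C\setminus\{0\})\times\C$, write $x=\log|z|^2$ and put
\begin{equation}\label{eq:worm}
 \rho_0(z,w)=|w|^2-2\re(we^{-ix})+\phi(x),\ \ \ \Omega=\{\rho_0<0\}.
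\end{equation}
This is the worm domain of Diederich--Forn{\ae}ss \cite{DFworm}.
It is bounded and pseudoconvex, with $C^\infty$ boundary.

\begin{proposition}\label{ex:worm}
Let $\kappa=\pi/(2\ell+\frac12)$. If $p(1-\kappa)>1$, then
$P_a\notin L^p(\lambda)$ for every $a\in\Omega$.
\end{proposition}

Since $\kappa\to0$ as $\ell\to\infty$, every given $p>1$ fails on some worm domain.

\begin{proof}
In this proof, $c$ denotes positive constants that may depend on $\Omega$, $a$
and $p$, but not on the small parameter $t$. Put
\[
 v(x,w)=\max_{|z|^2=e^x}\max\{g_a(z,w),-1\}.
\]
As a function of $(z,w)$, this is continuous and plurisubharmonic on $\Omega$,
with $g_a\le v$ and $-1\le v<0$. It is convex in $x$.

We first show that $v$ decays slowly as $w\to0$. Write $z=e^\zeta$ and
$w=e^\omega$, so that $x=2\re\zeta$. Since $2\cos1>1$, the convex domain
\[
 \bigl\{(\zeta,\omega):\re\omega<0,\ |\im\omega|<\ell+\tfrac12,\
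 |x|<\ell,\ |x-\im\omega|<1\bigr\}
\]
is mapped into $\Omega$. Its fibers over $\omega$ are nonempty vertical strips,
on which $v$ does not depend on $\im\zeta$.
By Kiselman's minimum principle \cite{Kiselman}, the infimum $v^*(\omega)$ of $v$
over the fiber is subharmonic on the half-strip
$\{\re\omega<0,\ |\im\omega|<\ell+\frac12\}$. It is also bounded and negative.
The maximum principle on $\{\re\omega<-1,\ |\im\omega|<\ell+\frac14\}$ gives
$v^*\le-ce^{\kappa\re\omega}\cos(\kappa\im\omega)$ there. In particular,
\begin{equation}\label{eq:slow}
 v^*(\omega)\le-c|w|^\kappa,\ \ \ \re\omega<-1,\ \ |\im\omega-\ell|\le\tfrac18.
\end{equation}

For small $t>0$ let $x_t=\ell+1/|\log t|$, so that $\phi(x_t)=t$.
The differences $x_{2t}-x_t$ and $x_{3t}-x_{2t}$ are comparable to $|\log t|^{-2}$.
Fix $z$ with $x_t<x<x_{2t}$, put $w_0=20te^{ix}$, and let $|w-w_0|\le t$.
Then $w=e^\omega$ with $\omega$ as in \eqref{eq:slow}. Hence there is
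$x^*\in(-\ell,\ell)$ with $|x^*-\im\omega|<1$ and $v(x^*,w)\le-ct^\kappa$.
For $x'\in[x^*,x_{3t}]$ we have $|x'-\im\omega|<1$ and $\phi(x')\le3t$.
As $19t\le|w|\le21t$, the points $(x',w)$ satisfy $\rho_0<0$.
Convexity and negativity of $v(\cdot,w)$ on $[x^*,x_{3t}]$ now give
\begin{equation}\label{eq:disc}
 v(x,w)\le-cm_t\ \ \text{for }|w-w_0|\le t,\ \ \ m_t:=t^\kappa|\log t|^{-2}.
\end{equation}

The slice of $\Omega$ over $z$ is the disc with center $e^{ix}$ and radius
$\sqrt{1-\phi(x)}$. Its positive Green function with pole $w_0$ is
\[
 G(w)=\frac12\log\left(1+\frac{\rho_0(z,w)\,\rho_0(z,w_0)}{(1-\phi(x))\,|w-w_0|^2}\right).
\]
Since $-\rho_0(z,w_0)$ is comparable to $t$, the function $G$ is bounded on
$|w-w_0|=t$, uniformly in $t$. For the same reason,
$G\ge-c\rho_0/t$ on the part of the slice where $|w|<4t$.
By \eqref{eq:disc} and the maximum principle, $v\le-cm_tG$ on the slice outside
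$\{|w-w_0|<t\}$. Consequently,
\[
 -g_a\ge c\,\frac{m_t}t\,\delta\ \ \text{on }U_t\cap\Omega,\ \ \
 U_t:=\{x_t<x<x_{2t},\ |w|<4t\}.
\]
The constant in Lemma~\ref{lem:compare}(2) does not depend on $U$.
Applying that lemma to $\max\{g_a,-1\}$, for which the same lower bound holds
on $U_t\cap\Omega$, we obtain
\begin{equation}\label{eq:density-large}
 P_a\ge c\,(m_t/t)^2\ \ \ \lambda\text{-almost everywhere on }
 E_t:=U_t\cap\partial\Omega.
\end{equation}

It remains to bound $\lambda(E_t)$ from below. In the coordinates $(\zeta,w)$,
the Levi form of $\rho_0$, evaluated on the tangent vector
$(\partial\rho_0/\partial w,-\partial\rho_0/\partial\zeta)$ at a boundary
point, equals
\[
 (1-\phi)\bigl(|w|^2+\phi+\phi''\bigr)+\phi'\bigl(\phi'-2\im(we^{-ix})\bigr).
\]
On $E_t$ this is at least $t/2-8t|\phi'|\ge t/4$, because $\phi'(x)\to0$ as
$x\downarrow\ell$. Over each $z$ with $x_t<x<x_{2t}$, the boundary circle of
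the slice passes within $2t$ of $w=0$. It therefore meets $\{|w|<4t\}$ in an
arc of length at least $2t$. Thus $\sigma(E_t)\ge ct|\log t|^{-2}$ and
$\lambda(E_t)\ge ct^2|\log t|^{-2}$. Together with \eqref{eq:density-large},
this yields
\[
 \int_{\partial\Omega}P_a^{\,p}\,d\lambda
 \ge c\,t^{2-2p(1-\kappa)}\,|\log t|^{-4p-2}.
\]
The right side tends to infinity as $t\downarrow0$ when $p(1-\kappa)>1$.
\end{proof}

\section*{Declaration of AI assistance}
This article, including its proofs, was produced by an AI system.

\end{document}
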